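# A short proof of the sharp lower bound for the nodal volume of harmonic functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Logunov, Priya and Sartori proved that a harmonic function with doubling index $N$ that vanishes at the centre of a ball has nodal volume at least $c_\varepsilon N^{1-\varepsilon}$. Wang recently obtained the sharp bound $cN$. We give a short, self-contained proof of the sharp bound, which also proves Nadirashvili's conjecture. The only properties of the function that we use are Harnack's inequality and the Cauchy estimates. The main tool is a truncated Sobolev inequality on the circle, which follows from the maximum principle and Parseval's identity.

## 1. Introduction

Let $n\ge2$, let $B(x,r)\subset\mathbb R^n$ be the open ball, and write $B_r=B(0,r)$. For a real harmonic function $u\not\equiv0$, put
$$
Z=\{u=0\},\qquad M(x,r)=\sup_{B(x,r)}|u|,\qquad N(x,r)=\log\frac{M(x,r)}{M(x,r/2)}.
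$$

**Theorem.** *There is $c=c(n)>0$ such that every harmonic function $u\not\equiv0$ in $B_4$ with $u(0)=0$ satisfies*
$$
\mathcal H^{n-1}(Z\cap B_2)\ \ge\ c\,\bigl(1+N(0,1)\bigr).
$$

The functions $\operatorname{Re}(x_1+ix_2)^k$ show that the linear order is optimal. The Theorem contains the main result of Logunov, Priya and Sartori [LPS, Theorem 1.2]:

**Corollary.** *Under the same hypotheses, let $\mathcal N=\log_2\bigl(\sup_{B_1}|u|/\sup_{B_{1/2}}|u|\bigr)$. Then for every $\varepsilon>0$,*
$$
\mathcal H^{n-1}(Z\cap B_2)\ge c(n,\varepsilon)\,\mathcal N^{1-\varepsilon}.
$$

### Previous results

Logunov [L2] proved Nadirashvili's conjecture, which is the bound $\mathcal H^{n-1}(Z\cap B_2)\ge c(n)$. The Corollary was proved in [LPS] by a multiscale induction built on the estimates of [L1, L2] for the distribution of doubling indices. The linear bound is stated there as Conjecture 1.3.

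Wang [W] proved that conjecture, so **the statement of the Theorem is due to Wang**. His proof is the simplest earlier one known to us. It avoids multiscale induction by comparing the nodal volume with a fractional moment of $|\nabla u|/|u|$, and it has three parts.

1. The moment is bounded below on balls of stable growth. This uses a compactness theorem for normalized logarithms of holomorphic functions, together with a Remez-type inequality of Erdélyi. The compactness theorem is proved through Blaschke factorization, weak limits of zero measures, harmonic measure, reflection, and identification of a boundary trace.
2. The stable growth assumption is removed using [LPS, Lemma 6.5], a decomposition into frequency layers, and a weighted Hölder summation.
3. The moment is bounded above using Logunov's theorem, which Wang reproves in an appendix.

### What is new

The contribution of this paper is a simpler proof.

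* One explicit inequality (Lemma 1) replaces the compactness theorem. It controls the value of a function at a prescribed point, so it can be averaged over the segments issuing from a maximum point of $|u|$. No Remez inequality is needed.
* One maximization (Proposition 3) selects a single ball of stable growth, and this ball already gives the linear bound. We use no frequency function, monotonicity formula, three-balls inequality, or summation over layers.
* No earlier result on nodal sets is quoted. Nadirashvili's conjecture and the linear bound both come from one inequality, (7) below, and $c(n)$ can be computed from the proof.

### Ideas taken from earlier work

The route through the logarithmic gradient and holomorphic restrictions to lines appears in [W], as does the use of a Cayley transform. Holomorphic extension in nodal geometry goes back to Donnelly and Fefferman [DF]. Stable growth was introduced in [LPS]. Lemma 4 is a standard argument; compare [LPS, Lemma 2.1]. The final choice of a ball of almost minimal nodal density is due to Logunov [L2, §7]. Such a choice is also used in the appendix of [W], for which Wang credits a remark of Greilhuber, Logunov and Sodin.

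## 2. Two textbook facts

Constants $c,C>0$ depend only on $n$ unless stated otherwise, and $|E|$ denotes Lebesgue measure. Let $h$ be harmonic in $B(x,r)$. We use the following two facts [GT, Theorems 2.5 and 2.10].

**(H) Harnack's inequality.** If $h\ge0$, then $C_0^{-1}h(x)\le h\le C_0h(x)$ on $B(x,2r/3)$, where $C_0=C_0(n)>1$.

**(C) Cauchy estimates.** If $|\alpha|=k\ge1$, then $|\partial^\alpha h(x)|\le(nk/r)^k\sup_{B(x,r)}|h|$.

Applying (H) to $|u|$ and then (C) with $k=1$ gives a constant $C_1=C_1(n)$ such that
$$
|\nabla u(x)|\le \frac{C_1}{r}\,|u(x)|\qquad\text{if $u$ has no zero in }B(x,r).\tag{1}
$$

Fix the integer $R=\lceil 6en^{3/2}\rceil$, and let $u$ be harmonic and bounded in $B_R$. For $z\in\mathbb C^n$ with $|z|<3$, (C) bounds the degree $k$ part of the Taylor series of $u$ at $0$ by
$$
\Bigl(\frac{nk}{R}\Bigr)^k\frac{(3\sqrt n)^k}{k!}\,M(0,R)\le 2^{-k}M(0,R).
$$
Hence $u|_{B_3}$ has a holomorphic extension, still denoted by $u$, with
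$$
|u(z)|\le 2M(0,R)\qquad(z\in\mathbb C^n,\ |z|<3).\tag{2}
$$

## 3. A truncated Sobolev inequality

Write $\langle\varphi\rangle=\frac1{2\pi}\int_0^{2\pi}\varphi(t)\,dt$.

**Lemma 1.** *Let $f$ be holomorphic near the annulus $A=\{\zeta\in\mathbb C:\frac12\le|\zeta|\le1\}$ and real on the unit circle. Suppose that $1+|f|^2\le e^D$ on $A$, where $D>0$. Then $v(t)=\frac12\log\bigl(1+f(e^{it})^2\bigr)$ satisfies*
$$
v(0)-\langle v\rangle\ \le\ 9\,\bigl\langle\min(|v'|,D)^2\bigr\rangle^{1/2}.
$$

Without the truncation at $D$, this is the usual Sobolev inequality on the circle. The truncation says that the growth of $v$ cannot all take place on a small set where $v'$ is huge.

*Proof.* Since $v$ is real analytic, there is a function $F$, holomorphic near the closed unit disc, with $\operatorname{Re}F(e^{it})=v(t)$. We have $\operatorname{Re}F\ge0$ in the disc and $\operatorname{Re}F(0)=\langle v\rangle$. Put $w(\zeta)=\zeta F'(\zeta)$. In polar coordinates $\zeta=re^{it}$,
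$$
\operatorname{Re}w=\partial_r\operatorname{Re}F,\qquad \operatorname{Im}w=-v'\qquad\text{on the unit circle.}
$$

*Step 1: $\operatorname{Re}w\le D$.* The function $V=\frac12\log(1+|f|^2)$ is smooth and subharmonic, since $\Delta V=2|f'|^2/(1+|f|^2)^2$. On the unit circle $f$ is real and $\partial_rf=-i\partial_tf$ is purely imaginary, so $\partial_rV=0$ there.

The subharmonic function
$$
\Phi=V-\operatorname{Re}F+D\log|\zeta|
$$
vanishes on $|\zeta|=1$ and is at most $D/2-D\log2<0$ on $|\zeta|=\frac12$. Therefore $\Phi\le0$ on $A$, and on the unit circle
$$
0\le\partial_r\Phi=D-\operatorname{Re}w .
$$
By the maximum principle, $\operatorname{Re}w\le D$ in the closed disc.

*Step 2: a bounded function.* By Step 1, $|2D-w|\ge\max(D,|w|)$. So
$$
g=\frac{w}{2D-w}
$$
is holomorphic near the closed disc, with $g(0)=0$ and $|g|\le1$ on the closed disc. Since $\operatorname{Im}g=2D\operatorname{Im}w/|2D-w|^2$, we get
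$$
|\operatorname{Im}g(e^{it})|\le\frac2D\min(|v'(t)|,D).\tag{3}
$$
Moreover,
$$
\operatorname{Re}w\le2D|g|\qquad\text{in the disc.}\tag{4}
$$
To see this, write $w=a+ib$. There is nothing to prove if $a\le0$. If $0<a\le D$, then
$$
|g|^2\ge\frac{a^2+b^2}{4D^2+b^2}\ge\frac{a^2}{4D^2}.
$$

*Step 3: Parseval.* Write $g=\sum_{k\ge1}g_k\zeta^k$ and $\eta=\langle\min(|v'|,D)^2\rangle^{1/2}$. Parseval's identity and (3) give
$$
\sum_{k\ge1}|g_k|^2=2\bigl\langle(\operatorname{Im}g(e^{it}))^2\bigr\rangle\le\frac{8\eta^2}{D^2}.
$$
By Cauchy–Schwarz, $|g(r)|\le\frac{\sqrt8\,\eta}{D}\frac r{\sqrt{1-r^2}}$ for $0\le r<1$. Now (4) yields
$$
v(0)-\langle v\rangle=\operatorname{Re}\bigl(F(1)-F(0)\bigr)=\int_0^1\operatorname{Re}w(r)\,\frac{dr}r
\le2\sqrt8\,\eta\int_0^1\frac{dr}{\sqrt{1-r^2}}=\sqrt8\,\pi\eta\le9\eta.\qquad\blacksquare
$$

## 4. Growth forces many separated zeros

A *nodal packing* of a ball $B$ is a finite family of disjoint balls $B(z_i,r_i)\subset B$ with $u(z_i)=0$. Its *size* is $\sum_i r_i^{n-1}$. We first construct large nodal packings when the growth is stable.

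**Proposition 2.** *For every $K\ge1$ there are $N_0\ge1$ and $c_0>0$, depending only on $n$ and $K$, with the following property. Suppose that $N\ge N_0$, that $u$ is harmonic in $B_R$, and that*
$$
M(0,\tfrac12)\le1,\qquad M(0,1)=e^N,\qquad M(0,R)\le e^{KN}.
$$
*Then $B_2$ has a nodal packing of size at least $c_0N$.*

*Proof.* Put
$$
W=\tfrac12\log(1+u^2),\qquad \delta=\frac{4^{-n}}{108},\qquad E=\{x\in\overline{B_1}:|\nabla W(x)|\ge\delta N\}.
$$
We show that $|E|$ is bounded below, and then that every point of $E$ is close to $Z$.

*Step 1: averaging over segments.* Choose $x_0\in\overline{B_1}$ with $|u(x_0)|=e^N$. Let $y\in B_1$ and $t\in[0,2\pi]$ be independent and uniformly distributed, and set
$$
s=\frac{1-\cos t}2,\qquad X=(1-s)x_0+sy\in\overline{B_1}.
$$
For fixed $y$, consider
$$
f(\zeta)=u\Bigl(\frac{x_0+y}2+\frac{x_0-y}4\,(\zeta+\zeta^{-1})\Bigr).
$$
Then $f(e^{it})=u(X)$ and $f(1)=u(x_0)$. For $\zeta\in A$, the argument of $u$ has norm at most $9/4$. By (2), $f$ is holomorphic near $A$, and $1+|f|^2\le1+4e^{2KN}\le e^{4KN}$ on $A$.

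Apply Lemma 1 with $D=4KN$. Here $v(t)=W(X)$, and $|v'(t)|\le|\nabla W(X)|$ because $|\partial X/\partial t|\le1$. Averaging over $y$ and using Cauchy–Schwarz, we obtain
$$
\mathbb E\bigl[W(x_0)-W(X)\bigr]\le9\Bigl(\mathbb E\bigl[\min(|\nabla W(X)|,4KN)^2\bigr]\Bigr)^{1/2}
\le9N\Bigl(\delta^2+16K^2\,\mathbb P(X\in E)\Bigr)^{1/2}.\tag{5}
$$

*Step 2: $E$ is large.* The difference $W(x_0)-W(X)$ is always nonnegative. If $|y|<\frac14$ and $s\ge\frac34$, then $X\in B_{1/2}$, and the difference is at least $N-\frac12\log2\ge N/2$. This event has probability $4^{-n}/3$. So the left side of (5) is at least $18\delta N$, and therefore
$$
\mathbb P(X\in E)\ge p:=\frac{3\delta^2}{16K^2}.
$$
Choose $\sigma=\sigma(n,K)>0$ with $\mathbb P(s<\sigma)\le p/2$. Given $s>0$, the point $X$ is uniformly distributed in a ball of radius $s$. Hence $p\le p/2+|E|/(\sigma^n|B_1|)$, that is,
$$
|E|\ge\tfrac12\,p\,\sigma^n|B_1|.\tag{6}
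$$

*Step 3: the packing.* Put $r=2C_1/(\delta N)$, and take $N_0$ so large that $r\le\frac12$. For every $x\in E$, the ball $B(x,r)\subset B_{3/2}$ contains a zero of $u$. Otherwise (1) would give
$$
|\nabla W(x)|\le\frac{|\nabla u(x)|}{|u(x)|}\le\frac{\delta N}2.
$$
Let $z_1,\dots,z_J$ be a maximal subset of $Z\cap B_{3/2}$ with pairwise distances at least $2r$. The balls $B(z_i,r)$ form a nodal packing of $B_2$, and the balls $B(z_i,3r)$ cover $E$. By (6), $J(3r)^n\ge p\sigma^n/2$. The size of the packing is thus
$$
Jr^{n-1}\ge\frac{p\,\sigma^n}{2\cdot3^n\,r}=c_0N.\qquad\blacksquare
$$

Next we remove the upper bound on the growth.

**Proposition 3.** *There are $N_1,c_1>0$, depending only on $n$, with the following property. If $u\not\equiv0$ is harmonic in a ball containing $\overline{B(x,2r)}$ and $N(x,r)\ge N_1$, then $B(x,2r)$ has a nodal packing of size at least $c_1N(x,r)\,r^{n-1}$.*

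*Proof.* By translation and scaling, assume $x=0$ and $r=1$. The function $m(t)=\log M(0,t)$ is continuous and nondecreasing on $[\frac12,2]$.

Call a possibly degenerate interval $[a,b]\subset[\frac12,2]$ *admissible* if $b+4R(b-a)\le2$. The admissible pairs $(a,b)$ form a compact set. Choose an admissible interval $[t-\rho,t]$ that maximizes
$$
(b-a)^{n-1}\bigl(m(b)-m(a)\bigr).
$$
Write $N'=m(t)-m(t-\rho)$, so that the maximum is $S=\rho^{n-1}N'$.

Divide $[\frac12,1]$ into $2R$ intervals of length $1/(4R)$. They are all admissible, and the increments of $m$ on them add up to $N(0,1)$. Hence $S\ge(4R)^{-n}N(0,1)>0$. In particular $\rho>0$. Admissibility gives $\rho\le\frac14$, so
$$
N'\ge S\ge(4R)^{-n}N(0,1).
$$

Now divide $[t,t+2R\rho]$ into $4R$ intervals of length $\rho/2$. They are all admissible, because $t+2R\rho+4R(\rho/2)\le2$. By maximality, $m$ increases by at most $2^{n-1}N'$ on each of them. Hence
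$$
m(t+2R\rho)-m(t-\rho)\le KN',\qquad K:=1+2^{n+1}R.
$$

Choose $x_0\in\overline{B_t}$ with $|u(x_0)|=M(0,t)$, and put $q=(1-2\rho/t)x_0$. Since $t\ge\frac12\ge2\rho$, we have $|q|\le t-2\rho$ and $|x_0-q|\le2\rho$. Therefore
$$
B(q,\rho)\subset B_{t-\rho},\qquad x_0\in\overline{B(q,2\rho)}\subset\overline{B_t},\qquad B(q,2R\rho)\subset B_{t+2R\rho}\subset B_2 .
$$
These inclusions show that
$$
\tilde u(y)=\frac{u(q+2\rho y)}{M(0,t-\rho)}
$$
satisfies the three growth conditions of Proposition 2, with $N'$ in place of $N$. Take $N_1=(4R)^nN_0$, so that $N'\ge N_0$. Applying Proposition 2 and scaling back, we get a nodal packing of $B(q,4\rho)\subset B_2$ of size at least
$$
c_0N'(2\rho)^{n-1}\ge c_0S\ge c_0(4R)^{-n}N(0,1).\qquad\blacksquare
$$

## 5. From zeros to nodal volume

From now on, $u\not\equiv0$ is harmonic in $B_4$, and $\mu(B)=\mathcal H^{n-1}(Z\cap B)$. We need two crude estimates.

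**Lemma 4.** *If $z\in Z$ and $B(z,r)\subset B_2$, then $\mu(B(z,r))\ge c\,\bigl(e^{-N(z,r)}r\bigr)^{n-1}$.*

*Proof.* Rescale so that $z=0$, $r=1$ and $M(0,\frac12)=1$. Then $|u|\le e^N$ in $B_1$, where $N=N(0,1)$.

Let $a=\max_{\overline{B_{3/4}}}u\ge0$. By (H), $0\le a-u\le C_0a$ on $B_{1/2}$. So $|u|\le C_0a$ there, which gives $a\ge1/C_0$. The same argument applies to $-u$. Thus $\overline{B_{3/4}}$ contains a point where $u\ge1/C_0$ and a point where $u\le-1/C_0$.

By (C), $|\nabla u|\le Ce^N$ in $B_{7/8}$. Hence $B_1$ contains two balls of the same radius $ce^{-N}$, with $u>0$ on the first and $u<0$ on the second. Each segment joining a point of the first ball to its translate in the second meets $Z$. So the orthogonal projection of $Z\cap B_1$ along these segments contains an $(n-1)$-dimensional ball of radius $ce^{-N}$. Since projections do not increase $\mathcal H^{n-1}$, the lemma follows. $\blacksquare$

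**Lemma 5.** *For $x\in B_2$ and $0<r\le1$, the quantity $N(x,r)$ is bounded by a constant depending on $u$.*

*Proof.* Since $u$ is real analytic and $u\not\equiv0$, it vanishes to infinite order at no point. As $\overline{B_2}$ is compact, there are an integer $k$ and $\gamma>0$ such that $\max_{|\alpha|\le k}|\partial^\alpha u|\ge\gamma$ on $\overline{B_2}$. Thus
$$
T:=\max_{|\alpha|\le k}r^{|\alpha|}|\partial^\alpha u(x)|\ge\gamma r^k .
$$
Taylor's formula gives $M(x,r)\le C_u(T+r^{k+1})\le C_u'T$, while (C) gives $T\le C_u''M(x,r/2)$. The constants depend on $u$ but not on $x$ or $r$. $\blacksquare$

Lemma 5 serves only to show that an infimum is positive. Its constant does not enter the final bound.

**Proof of the Theorem.** We may assume that $\mu(B_2)<\infty$. Define
$$
\theta=\inf\Bigl\{\frac{\mu(B(z,r))}{r^{n-1}}:\ z\in Z,\ B(z,r)\subset B_2\Bigr\}.
$$
Since $u(0)=0$, the ball $B_2$ is allowed here, so $\theta<\infty$. Lemmas 4 and 5, applied to $B(z,r/2)$, show that $\theta>0$.

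Each ball $B(z_i,r_i)$ of a nodal packing inside $B_2$ has $\mu$-measure at least $\theta r_i^{n-1}$. Proposition 3 therefore gives
$$
\mu(B(x,2r))\ge c_1\,\theta\,N(x,r)\,r^{n-1}\qquad\text{if }B(x,2r)\subset B_2\text{ and }N(x,r)\ge N_1.\tag{7}
$$
We use (7) twice.

First, choose a ball $B(z,2r)\subset B_2$ with $z\in Z$ and $\mu(B(z,2r))\le2\theta(2r)^{n-1}$. Since $0<\theta<\infty$, inequality (7) forces
$$
N(z,r)\le\max(N_1,\,2^n/c_1).
$$
This bound depends only on $n$. Lemma 4 now gives
$$
2^n\theta\,r^{n-1}\ge\mu(B(z,r))\ge c\,r^{n-1}.
$$
Hence $\theta\ge c(n)$, and in particular $\mu(B_2)\ge c(n)$. This is Nadirashvili's conjecture, and it proves the Theorem when $N(0,1)<N_1$.

Second, if $N(0,1)\ge N_1$, then (7) with $x=0$ and $r=1$ gives
$$
\mu(B_2)\ge c_1\theta\,N(0,1)\ge c\,N(0,1).
$$
Together with $\mu(B_2)\ge c(n)$, this proves the Theorem. $\blacksquare$

**Proof of the Corollary.** Apply (H) to the nonnegative functions $M(0,1)\pm u$ in $B_1$. Since $u(0)=0$, we get $M(0,\frac12)\le(1-C_0^{-1})M(0,1)$. So $\mathcal N=N(0,1)/\log2\ge c_2$ for some $c_2=c_2(n)>0$. For every $\varepsilon>0$, the Theorem then gives
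$$
\mu(B_2)\ge c\,\mathcal N\ge c\,c_2^{\varepsilon}\,\mathcal N^{1-\varepsilon}.\qquad\blacksquare
$$
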